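# Topological equisingularity and the multiplicity of hypersurfaces

Claude

*Autonomous unpublished manuscript*

## Summary

This text concerns Zariski's multiplicity question for families of hypersurfaces whose singularities need not be isolated.

After the reminders of §0, we attach in §1 to a holomorphic function $f$ a sequence of sheaves $\mathcal M_m(f)$, made from jets of arcs, whose stalks determine the multiplicity. The basic result is in §2: the microsupport of $\mathcal M_m(f)$ lies in that of the vanishing cycles of $f$. Its proof uses spaces of trigonometric polynomials and two relations of integral dependence. In §3 this estimate is combined with topological triviality.

In §4 we prove that, in every dimension, the multiplicity is constant along the strata of a topologically equisingular stratification. In §5 we prove that a topologically trivial family is equimultiple, with no hypothesis on strata, when its singular loci have dimension at most two. This covers all families of reduced hypersurfaces in $\mathbf C^3$ and $\mathbf C^4$. The results are collected in §6, together with the case left open. The complements discuss related work.

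## Preamble

References are listed at the end of the section where they first occur. Results quoted without proof are stated before they are used. No Floer theory is needed.

## Introduction

Lejeune-Jalabert and Teissier [LT] translated inequalities between holomorphic functions into statements about integral closure, with a view to equisingularity. One of the oldest questions in that subject is Zariski's [Z]: does topological equisingularity force equimultiplicity?

For two unrelated germs, a recent preprint gives a negative answer, already in $\mathbf C^4$ [O]. For families there are two main positive results. Hironaka [H] proved equimultiplicity along Whitney strata. Fernández de Bobadilla and Pełka [FP] proved it, by Floer homology, for topologically trivial families of *isolated* singularities. They record the non-isolated case as open. We prove the following.

**Theorem A.** *Let a hypersurface $V$ in a complex manifold $X$ be stratified so that, near each point of each stratum, the stratified pair $(X,V)$ is topologically a product over that stratum, for some holomorphic retraction. Then the multiplicity of $V$ is constant on each stratum.*

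*Likewise, a topologically trivial family of hypersurfaces is equimultiple if its trivialization respects such stratifications of the fibres, for instance Whitney stratifications.*

Neither the dimension of $V$ nor that of its singular locus is restricted. The statement contains the two results just quoted.

**Theorem B.** *A topologically trivial family of reduced hypersurface germs whose singular loci have dimension at most two is equimultiple. In particular, Zariski's question for families has a positive answer in $\mathbf C^3$ and $\mathbf C^4$.*

Both come from one estimate.

**Theorem C.** *For every holomorphic function $f$ and every $m\ge1$, one has $SS(\mathcal M_m(f))\subset SS(\phi_f)$ along $f^{-1}(0)$.*

The vanishing cycles $\phi_f$ are a topological object. The sheaves $\mathcal M_m(f)$ are analytic objects, and they see the multiplicity. Theorem C links the two.

We do not settle the case where the singular locus has dimension at least three and nothing is assumed about strata; see 6.2.

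### References

[FP] J. Fernández de Bobadilla, T. Pełka, *Symplectic monodromy at radius zero and equimultiplicity of μ-constant families*, Ann. of Math. 200 (2024).

[H] H. Hironaka, *Normal cones in analytic Whitney stratifications*, Publ. Math. IHÉS 36 (1969).

[LT] M. Lejeune-Jalabert, B. Teissier, *Clôture intégrale des idéaux et équisingularité*, Ann. Fac. Sci. Toulouse Math. 17 (2008).

[O] OpenAI, *Ambiently homeomorphic isolated hypersurface germs in ℂ⁴ with multiplicities four and five*, preprint, github.com/openai/math, 2026.

[Z] O. Zariski, *Some open questions in the theory of singularities*, Bull. Amer. Math. Soc. 77 (1971).

## 0. Microsupport, vanishing cycles, the gradient inequality

A *sheaf* is an object of the bounded derived category of sheaves of $\mathbf C$-vector spaces. It is *locally constant* if its cohomology sheaves are. For $Z$ locally closed, $\mathcal F_Z$ is the restriction of $\mathcal F$ to $Z$, extended by zero. A complex covector is identified with its real part.

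### 0.1. Some reminders on the microsupport

The numbers in parentheses refer to [KS].

a) In a distinguished triangle, the microsupport of each term lies in the union of the other two. If $\mathcal F$ is supported on a closed submanifold $S$, then $SS(\mathcal F)$ consists of the covectors whose restriction to $S$ lies in $SS(\mathcal F|_S)$. In that case $\mathcal F|_S$ is locally constant if and only if $SS(\mathcal F)\subset T^*_SX$ (5.1.3, 5.4.4, 5.4.5).

b) Let $\varphi$ be a real function with $d\varphi\ne0$ on $\{\varphi=0\}$. The nonzero covectors of $SS(\mathbf C_{\{\varphi\ge0\}})$ are the positive multiples of $d\varphi$ along $\{\varphi=0\}$. Those of $SS(\mathbf C_{\{\varphi>0\}})$ are the negative multiples (5.3.3).

c) The following three bounds hold (5.4.14, 5.4.4, 5.4.13).

- If no nonzero covector of $SS(\mathcal F)$ is opposite to one of $SS(\mathcal G)$, then $SS(\mathcal F\otimes\mathcal G)\subset SS(\mathcal F)+SS(\mathcal G)$.
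- If $q$ is proper on the support of $\mathcal F$ and $\zeta\in SS(Rq_*\mathcal F)$, then $q^*\zeta\in SS(\mathcal F)$ at some point of the fibre.
- If $SS(\mathcal F)$ contains no nonzero covector conormal to a submanifold $S$, then $SS(\mathcal F|_S)$ consists of restrictions of covectors of $SS(\mathcal F)$.

d) Let $\zeta$ be a nonzero covector and $\Omega$ an open conic neighbourhood of it. There is a family of locally closed sets $R$, contained in the projection of $\Omega$ and depending only on $\zeta$ and $\Omega$, such that for every sheaf $\mathcal F$
$$SS(\mathcal F)\cap\Omega=\emptyset\ \Longrightarrow\ H^*_c(R,\mathcal F)=0\text{ for all }R\ \Longrightarrow\ \zeta\notin SS(\mathcal F).$$
The $R$ are small truncated cones with the base removed (5.1.1 and its proof).

e) Let $Y$ be locally compact and let $B$ be a ball or a box, open or closed. A sheaf on $Y\times B$ which is locally constant on each $\{y\}\times B$ is the inverse image of a sheaf on $Y$ (2.7.8).

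### 0.2. Vanishing cycles

Let $f$ be holomorphic and nowhere locally constant on $X$. Put $V=f^{-1}(0)$ and let $\Sigma$ be the critical locus. We always shrink $X$ around $V$ so that $\Sigma\subset V$.

Let $q:\{(x,s):e^s=f(x)\}\to X$ be the projection. The sheaf $\phi_f$ is the cone of $\mathbf C_V\to(Rq_*\mathbf C)_V$, shifted so as to be perverse. Its support is $\Sigma$.

a) (Kashiwara, Lê–Mebkhout; see [LM] and [Ma, §8].) The set $SS(\phi_f)$ consists of the $(x,\xi)$ with $x\in\Sigma$ and $\xi$ in a limit of lines $\mathbf C\,df(x_j)$, where $x_j\to x$ and $df(x_j)\neq0$.

b) ([Ma, §8].) Let $\mathcal F$ be complex constructible and $g$ holomorphic. If the vanishing cycles of $\mathcal F$ along $g-c$ are zero for every $c\in\mathbf C$, then the graph of $dg$ does not meet $SS(\mathcal F)$.

### 0.3. The gradient inequality

Near a zero of a holomorphic function $F$, one has $|F|^\vartheta\le \mathrm{const}\cdot|dF|$ for some $\vartheta\in[1/2,1)$. This is Łojasiewicz's inequality. In the notation of [LT, Complément 1] it reads $\bar\nu_{j(F)}(F)>1$.

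### References

[KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[LM] Lê D. T., Z. Mebkhout, *Variétés caractéristiques et variétés polaires*, C. R. Acad. Sci. Paris 296 (1983).

[Ma] D. Massey, *Calculations with characteristic cycles*, arXiv:1101.4304; see also *Singularities and enriched cycles*, Pacific J. Math. 215 (2004).

## 1. The jet sheaves of a function

Let $F$ be holomorphic on an open set $U\subset\mathbf C^n\times\mathbf C^p$. We write $y=(z,t)$ and $f_t=F(\cdot,t)$. The case $p=0$ is allowed. Fix $m\geq1$ and put $J=(\mathbf C^n)^m$.

**1.1. Definition.** For $y\in U$ and $a=(a_1,\dots,a_m)\in J$, let $w(y,a)$ be the coefficient of $\tau^m$ in $F(z+a_1\tau+\dots+a_m\tau^m,t)$. With $\pi:U\times J\to U$ the projection, the *$m$-th jet sheaf* is
$$\mathcal M_m(F)=R\pi_!\,\mathbf C_{\{\operatorname{Re}w\ge0\}}.$$

Jets are taken in the variables $z$ only. By base change, $\mathcal M_m(F)$ restricts to $\mathcal M_m(f_t)$ on each fibre of $t$.

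The function $w$ is polynomial in $a$. For $r\cdot a=(ra_1,\dots,r^ma_m)$ it satisfies $w(y,r\cdot a)=r^mw(y,a)$.

**1.2. Proposition.** *Let $y=(z,t)$, and let $d$ be the order of $f_t-f_t(z)$ at $z$.*

i) *If $d=1$, then $\mathcal M_m(F)_y=0$.*

ii) *$\mathcal H^{2mn}(\mathcal M_m(F))_y\neq0$ if and only if $d>m$.*

iii) *If $d=m$ and $g$ is the initial form of $f_t-f_t(z)$, then $\mathcal H^{2mn-1-k}(\mathcal M_m(F))_y\simeq\widetilde H_k(\{g=1\})$.*

*Proof.* Put $\Phi=\{a:w(y,a)=1\}$. By weighted homogeneity, the open set $\{a:\operatorname{Re}w(y,a)<0\}$ is the product of $\Phi$ and a half-plane. Poincaré duality and the exact sequence of this open subset of $J$ give
$$\mathcal H^{2mn-1-k}(\mathcal M_m(F))_y\simeq\widetilde H_k(\Phi),\qquad k\ge-1.$$
Here $\widetilde H_{-1}(\Phi)\ne0$ exactly when $\Phi$ is empty, that is, when $w(y,\cdot)=0$.

If $d=1$, then $w$ is the sum of $d_zF(y)\cdot a_m$ and a function of $a_1,\dots,a_{m-1}$. So $\Phi$ is contractible, which proves i).

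If $d>m$, then $w(y,\cdot)=0$. If $d\le m$, choose a line through $z$ on which the order is $d$. It can be parametrized so that $f_t-f_t(z)$ becomes $\tau^d+\tau^m$, so $w(y,\cdot)\neq0$. This proves ii).

If $d=m$, then $w(y,a)=g(a_1)$, which proves iii). ∎

**1.3. Example.** For $p=0$ and $m=1$ one has $w=df(x)\cdot a$. Hence $\mathcal M_1(f)=\mathbf C_\Sigma[-2n]$.

## 2. Integral dependence and the microsupport of the jet sheaves

**2.1. Theorem.** *Suppose that*
$$|d_tF|\le C\,|d_zF|\quad\text{on }U.\tag{$*$}$$
*Let $(\xi,\eta)$ be a nonzero covector of $SS(\mathcal M_m(F))$ at $y_0$. Then:*

i) *$d_zF(y_0)=0$;*

ii) *$|\eta|\le C|\xi|$, so that $\xi\ne0$;*

iii) *$\mathbf C\xi$ is a limit of lines $\mathbf C\,d_zF(y_j)$ with $y_j\to y_0$.*

By [LT, 2.1], condition $(*)$ says locally that the $\partial F/\partial t_i$ are integral over the ideal of the $\partial F/\partial z_j$. It is empty when $p=0$.

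The idea is to replace jets by loops. Along a loop, the inequalities $(*)$ and 0.3 can be used at each point. We fix notation and prove three lemmas.

Assertion i) follows from 1.2 i). Subtracting a constant, we assume $F(y_0)=0$. By 0.3 and $(*)$, there is a closed ball $B\subset U$ centred at $y_0$ on which
$$|F|^\vartheta\le C_1|d_zF|,\qquad 1/2\le\vartheta<1.\tag{1}$$
Let $A$ bound the norms of the first and second differentials of $F$ on $B$. Let $B'$ be the concentric open ball of half the radius.

For a large integer $N$, put
$$\varepsilon=1/\log N,\qquad b=N^{-1/2}.$$
Let $L^+$ be the space of sums $c^+=\sum_{k=1}^Nc_k\tau^k$, and $L^-$ the space of sums $c^-=\sum_{k=-N}^{-1}c_k\tau^k$, with $c_k\in\mathbf C^n$. On both we use the norm
$$\|c\|^2=\sum|k|\,|c_k|^2.$$
For $r>0$, define $r\cdot c$ by $(r\cdot c)_k=r^kc_k$.

Let $D^\pm\subset L^\pm$ be the closed balls of radius $\varepsilon$. For $c=c^++c^-$ with $c^\pm\in D^\pm$, the Cauchy–Schwarz inequality gives
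$$\sup_{|\tau|=1}|c(\tau)|\le\delta_N:=2\varepsilon(1+\log N)^{1/2},$$
and $\delta_N\to0$. Write $\langle\ \rangle$ for the mean over the circle $|\tau|=1$. For large $N$, the function
$$W(y,c^+,c^-)=\big\langle\tau^{-m}F(z+c(\tau),t)\big\rangle$$
is holomorphic on a neighbourhood of $B'\times D^+\times D^-$, and the loops involved stay in $B$. By Cauchy's formula, $W(y,c^+,0)=w(y,c_1,\dots,c_m)$. We abbreviate this to $w(y,c^+)$.

Finally put
$$Z_N=\{(y,c^+,c^-):\ y\in B',\ \|c^+\|<\varepsilon,\ \|c^-\|\le\varepsilon,\ \operatorname{Re}W\ge-b\},$$
$$\mathcal A_N=R\pi_!\,\mathbf C_{Z_N},$$
where $\pi$ is again the projection to $y$. The condition on $c^+$ is open and the condition on $c^-$ is closed; both choices matter.

**2.1.1. Lemma.**

i) *One has $\sum_k k\,c_k\cdot\partial W/\partial c_k=mW$.*

ii) *For $c^\pm\in D^\pm$ and $0<r\le1$,*
$$|W(y,r\cdot c^+,c^-)-w(y,r\cdot c^+)|\le A\,r^{m+1}\varepsilon.$$

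*Proof.* Replacing $c(\tau)$ by $c(e^{i\alpha}\tau)$ multiplies $W$ by $e^{im\alpha}$. Differentiating in $\alpha$ gives i), since $W$ is holomorphic.

The path $s\mapsto(s\cdot c^+,(s/r)\cdot c^-)$, for $r\le s\le1$, stays in $D^+\times D^-$. Integrating i) along it gives
$$W(y,r\cdot c^+,c^-)=r^m\,W(y,c^+,r^{-1}\cdot c^-).$$
The loop $r^{-1}\cdot c^-$ has coefficients $r^{|k|}c_k$, so its $L^2$ norm is at most $r\varepsilon$. Therefore $W(y,c^+,r^{-1}\cdot c^-)$ differs from $w(y,c^+)$ by at most $Ar\varepsilon$. ∎

**2.1.2. Lemma.** *There is a sequence $\kappa_N\to0$ with the following property. If $(\xi,\eta)$ is a nonzero covector of $SS(\mathcal A_N)$ at $y$, then $|\eta|\le C(1+\kappa_N)|\xi|$. Moreover there is a point $y'$ with $|y'-y|\le\delta_N$, $d_zF(y')\ne0$ and*
$$\operatorname{dist}\big(\xi,\mathbf C\,d_zF(y')\big)\le\kappa_N|\xi|.$$

*Proof.* Consider a point of $B'\times D^+\times D^-$ at which $\operatorname{Re}W=-b$ and
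$$d_c\operatorname{Re}W+\lambda_+\,d\|c^+\|^2-\lambda_-\,d\|c^-\|^2=0.\tag{2}$$
Here $\lambda_\pm\ge0$, and $\lambda_\pm=0$ unless $\|c^\pm\|=\varepsilon$. We first show that at such a point $d_yW$ is nonzero and satisfies the stated estimates.

Put $s_\pm=\sum_{\pm k>0}k^2|c_k|^2$. Evaluate (2) on the real vector field which generates the action $r\cdot c$. By 2.1.1 i),
$$2\lambda_+s_++2\lambda_-s_-=mb.\tag{3}$$
Both terms on the left are nonnegative. If $\lambda_\pm\ne0$ then $s_\pm\ge\varepsilon^2$, so $\lambda_\pm\le mb/(2\varepsilon^2)$.

Consider the loop of covectors
$$G(\tau)=\tau^{-m}d_zF(z+c(\tau),t),$$
with Fourier coefficients $G_k$. One has $d_zW=G_0$ and $\partial W/\partial c_k=G_{-k}$. By (2), $|G_{-k}|=2\lambda_\pm|k||c_k|$ for $0<\pm k\le N$. With (3) this gives
$$\sum_{0<|k|\le N}|G_k|^2=4\lambda_+^2s_++4\lambda_-^2s_-\le(mb/\varepsilon)^2.$$

The derivative of $\tau^mG$ along the circle has squared $L^2$ norm at most $A^2(s_++s_-)\le2A^2N\varepsilon^2$. Hence
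$$\sum_{|k|>N}|G_k|^2\le\frac{2A^2N\varepsilon^2}{(N-m)^2}=O(b^2).$$
Together these give
$$\|G-G_0\|_{L^2}=O(b\log N),\tag{4}$$
with a constant independent of $N$ and of the point.

On the other hand, by (1) and because $1/\vartheta\le2$,
$$b\le|W|\le\big\langle|F(z+c,t)|\big\rangle\le\big\langle(C_1|G|)^{1/\vartheta}\big\rangle\le\big(C_1\|G\|_{L^2}\big)^{1/\vartheta}.$$
So $\|G\|_{L^2}\ge b^\vartheta/C_1$. Since $\vartheta<1$, we have $b^{1-\vartheta}\log N\to0$. Comparing with (4), we get for large $N$
$$G_0\ne0,\qquad\|G-G_0\|_{L^2}\le\kappa_N|G_0|,\qquad\kappa_N\to0.$$

In particular $|G(\tau)-G_0|\le\kappa_N|G_0|$ for some $\tau$, and we take $y'=(z+c(\tau),t)$. By $(*)$,
$$|d_tW|\le C\langle|G|\rangle\le C(1+\kappa_N)|G_0|.$$
This proves the claim about $d_yW$.

Now $\mathbf C_{Z_N}$ is the tensor product of the constant sheaves of $\{\|c^+\|<\varepsilon,\ \|c^-\|\le\varepsilon\}$ and of $\{\operatorname{Re}W\ge-b\}$. By 2.1.1 i), $d\operatorname{Re}W\neq0$ on the level $-b$. By 0.1 b) and c):

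- the covectors in the microsupport of the first factor are the $\lambda_+d\|c^+\|^2-\lambda_-d\|c^-\|^2$, with $\lambda_\pm$ as above;
- the nonzero covectors in that of the second are positive multiples of $d\operatorname{Re}W$ along the level $-b$.

Two such nonzero covectors are never opposite, because $d_yW\ne0$ whenever (2) holds. The map $\pi$ is proper on the closure of $Z_N$. By 0.1 c), a nonzero covector of $SS(\mathcal A_N)$ is therefore a positive multiple of $d_yW$ at a point satisfying (2). ∎

**2.1.3. Lemma.** *Let $R\subset B'$ be locally closed. If $H_c^*(R,\mathcal A_N)=0$ for all large $N$, then $H_c^*(R,\mathcal M_m(F))=0$.*

*Proof.* For a locally closed set $Z$ lying over $B'$, write $H(Z)$ for the compactly supported cohomology of the part of $Z$ over $R$. There are restriction maps to closed subsets and extension maps from open subsets, and they commute with each other. The hypothesis is that $H(Z_N)=0$.

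For $\beta\ge0$ put
$$Q(\beta)=\Big\{(y,a)\in B'\times J:\ \sum k|a_k|^2<1,\ \operatorname{Re}w\ge-\beta\Big\},$$
$$P(\beta)=\{(y,c^+)\in B'\times L^+:\ \|c^+\|<1,\ \operatorname{Re}w\ge-\beta\}.$$

*First step.* Let $O$ be an open ball centred at $0$ in $J$ or $L^+$, or the image of such a ball under the action of some $\rho>0$. Each nonzero orbit of the action crosses $\partial O$ once, and the set $\{\operatorname{Re}w\ge0\}$ is invariant. So the part of this set outside $O$ is a product with $[1,\infty)$, and has no cohomology with compact supports. Consequently:

(5) The extension maps between the parts of $\{\operatorname{Re}w\ge0\}$ lying in such sets $O$, or in the whole space, are isomorphisms.

In particular $H(Q(0))=H^*_c(R,\mathcal M_m(F))$. Cohomology with compact supports commutes with filtered direct limits, so
$$H(Q(0))=\varinjlim_{\beta\to0}H(Q(\beta)).$$
It therefore suffices to find $\beta_N\to0$ such that the restriction $H(Q(\beta_N))\to H(Q(0))$ is zero.

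The set $P(\beta)$ is the product of $Q(\beta)$ and an open ball, compatibly with $\beta$. So it is enough to show that $H(P(\beta_N))\to H(P(0))$ is zero.

*Second step.* Put
$$r=b^{1/(m+1)},\qquad\rho=r\varepsilon,\qquad\beta_N=(1+A\varepsilon)\,b\,\rho^{-m}.$$
Then $\beta_N=(1+A\varepsilon)N^{-1/(2m+2)}(\log N)^m$ tends to $0$.

Let $O=\rho\cdot\{\|c^+\|<1\}$. The action of $\rho$ carries $P(\beta_N)$ and $P(0)$ onto
$$P'=\{c^+\in O,\ \operatorname{Re}w\ge-b-Ab\varepsilon\}\qquad\text{and}\qquad P'_0=\{c^+\in O,\ \operatorname{Re}w\ge0\}.$$

Let $Z'$ be the open subset of $Z_N$ where $c^+\in O$. Every element of $O$ is the transform by $r$ of an element of $D^+$. By 2.1.1 ii), $Z'$ is thus a closed subset of $P'\times D^-$.

Let $Z''$ be the closed subset of $Z_N$ where $c^-=0$ and $\operatorname{Re}w\ge0$. Since $D^-$ is a closed ball, we have maps
$$H(P')\simeq H(P'\times D^-)\longrightarrow H(Z')\longrightarrow H(Z_N)\longrightarrow H(Z'').$$
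The three arrows are a restriction, an extension and a restriction.

As $Z'\cap Z''=P'_0\times\{0\}$, the composite is also the restriction $H(P')\to H(P'_0)$ followed by the extension $H(P_0')\to H(Z'')$. This last map is an isomorphism by (5). Since $H(Z_N)=0$, the restriction $H(P')\to H(P'_0)$ is zero. ∎

*Proof of Theorem 2.1.* Let $\zeta=(\xi,\eta)$ be a nonzero covector at $y_0$ for which ii) or iii) fails.

There is an open conic neighbourhood $\Omega$ of $\zeta$, lying over $B'$, which misses $SS(\mathcal A_N)$ for all large $N$. Otherwise $\zeta$ would be a limit of covectors $\zeta_j\in SS(\mathcal A_{N_j})$ with $N_j\to\infty$, and 2.1.2 would give ii) and iii) in the limit.

Let $R$ run through the sets attached to $(\zeta,\Omega)$ in 0.1 d). Then $H^*_c(R,\mathcal A_N)=0$ for all large $N$. By 2.1.3, $H_c^*(R,\mathcal M_m(F))=0$. Hence $\zeta\notin SS(\mathcal M_m(F))$. ∎

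**2.2. Corollary (Theorem C).** *In the setting of 0.2, $SS(\mathcal M_m(f))\subset SS(\phi_f)$ for every $m\ge1$.*

*Proof.* Take $p=0$ in 2.1, and compare with 1.2 i) and 0.2 a). ∎

**2.3. Remark.** This already gives a short proof of the theorem of [FP] for holomorphic families. Suppose $f_t$ has an isolated singularity at $0$ with constant Milnor number. Then $\{d_zF=0\}$ is the $t$-axis, and $(*)$ holds [LS], [T]. So $\mathcal M_m(F)$ is supported on the axis. By 2.1 ii) and 0.1 a), it is locally constant there. By 1.2 ii), the order of $f_t$ is constant.

**2.4. Remark.** For non-isolated singularities, $(*)$ alone does not give equimultiplicity. Take the following variant of Perazzo's cubic:
$$F=xu^2+t^2uv+yv^2.$$
It satisfies $|\partial F/\partial t|\le2|t|\,|d_zF|$, with $z=(x,y,u,v)$. Yet the order of $f_t$ at $0$ is $3$ for $t=0$ and $2$ otherwise. The topology of the singular locus must also be used.

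### References

[LS] Lê D. T., K. Saito, *La constance du nombre de Milnor donne des bonnes stratifications*, C. R. Acad. Sci. Paris 277 (1973).

[T] B. Teissier, *Cycles évanescents, sections planes et conditions de Whitney*, Astérisque 7–8 (1973).

## 3. Topological triviality and integral dependence

Let $t:U\to B$ be a holomorphic submersion onto a ball. A *trivialization* of $(U,V)$ over $B$ is a homeomorphism $h:Y\times B\to U$ over $B$ such that $V$ is a union of *leaves* $h(\{y\}\times B)$.

The next statement is close to a theorem of Briançon, Maisonobe and Merle [BMM].

**3.1. Proposition.** *Let $V=f^{-1}(0)$, and suppose that $(U,V)$ has a trivialization over $B$. Then $\phi_f$ is constant along the leaves, and $SS(\phi_f)$ contains no nonzero covector pulled back by $t$.*

*Proof.* The complement of $V$ is a product with $B$. As $B$ is contractible, so is its covering defined by $\log f$. By the definition in 0.2, $h^{-1}\phi_f$ is then the inverse image of a sheaf on $Y$. This part uses only that $B$ is a topological ball.

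Let $\lambda$ be a nonzero linear form. Vanishing cycles along $\lambda\circ t-c$ depend only on this continuous function, and they are zero for a sheaf pulled back from $Y$. Apply 0.2 b). ∎

**3.2. Definition.** Let $I$ be an open interval and $u:Y\times I\to I$ the projection. A sheaf $\mathcal F$ on $Y\times I$ is *acyclic over $I$* if, for every $s\in I$, both $R\Gamma_{\{u\ge s\}}\mathcal F$ and $R\Gamma_{\{u\le s\}}\mathcal F$ vanish along $\{u=s\}$.

This condition is purely topological. It holds for inverse images of sheaves on $Y$. If it holds for two terms of a triangle, it holds for the third. On $I$ itself, it means that the sheaf is locally constant, by 0.1 a).

**3.3. Lemma.** *Let $h$ be a trivialization over $B$, and let $I\subset B$ be an open real segment. If $SS(\mathcal F)$ contains no nonzero covector pulled back by $t$, then $h^{-1}\mathcal F$ is acyclic over $I$.*

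*Proof.* The conormals of $t^{-1}(I)$ are pulled back by $t$, so the last bound of 0.1 c) applies. A covector which restricts to $\pm du$ on $t^{-1}(I)$ is also pulled back by $t$. Hence $\pm du$ is not in the microsupport of $\mathcal F|_{t^{-1}(I)}$. By the definition of the microsupport, this gives the required vanishing. ∎

**3.4. Lemma.** *Let $\mathcal F$ be acyclic over $I$, and let $Z\subset Y$ be closed. Suppose that $\mathcal F$ is locally constant on $\{y\}\times I$ for every $y\notin Z$.*

*Let $z\in Z$ be an interior point of a subset $K\subset Z$ homeomorphic to a closed ball, possibly of dimension $0$. If $\mathcal F$ is locally constant on $K\times\{s\}$ for every $s$, then it is locally constant on $\{z\}\times I$.*

Here "interior" is meant relative to $Z$.

*Proof.* By 0.1 e), $\mathcal F_{(Y\setminus Z)\times I}$ is an inverse image from $Y$, so it is acyclic over $I$. Hence so is $\mathcal F|_{Z\times I}$.

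By 0.1 e) again, $\mathcal F|_{K\times I}=u^{-1}\mathcal G$, where $\mathcal G=\mathcal F|_{\{z\}\times I}$. The point $z$ has a basis of contractible neighbourhoods in $Z$. So the stalks of 3.2 for $\mathcal F|_{Z\times I}$ at $(z,s)$ are those for $\mathcal G$ at $s$. Thus $\mathcal G$ is acyclic over $I$, hence locally constant. ∎

**3.5. Definition.** A *family* is a germ $F:(\mathbf C^n\times\mathbf C,0)\to\mathbf C$ with $F(0,t)=0$ and $f_0\ne0$. It is *topologically trivial* if there is a germ of homeomorphism $h(z,t)=(h_t(z),t)$ with $h_t(0)=0$ which carries $f_0^{-1}(0)\times\mathbf C$ onto $F^{-1}(0)$.

We may assume $h_0=\mathrm{id}$. We choose a representative $h:Y\times T\to U$, with $T$ a disc.

**3.6. Proposition.** *Let $F$ be topologically trivial. Suppose there is a finite filtration $Y=Y_r\supset\dots\supset Y_{-1}=\emptyset$ by closed sets such that:*

- *each $S_k=Y_k\setminus Y_{k-1}$ is a topological manifold;*
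- *for all $k$ and $t$, the sheaf $\mathcal M_m(f_t)$ is locally constant on $h_t(S_k)$.*

*Then the stalk $\mathcal M_m(f_t)_0$ is independent of $t$ near $0$, up to isomorphism.*

*Proof.* We first check $(*)$ near the origin. If $dF(0)\neq0$, then $d_zF(0)\ne0$ because $F(0,t)=0$, and there is nothing to prove. If $dF(0)=0$ and $(*)$ failed, then $\mathbf C\,dt$ would be a limit of lines $\mathbf C\,dF(y_j)$ with $y_j\to0$. By 0.2 a), this contradicts 3.1.

Shrink $Y$ and $T$ so that $(*)$ holds on $U$. Let $I\subset T$ be an open segment through $0$. By 2.1 ii) and 3.3, the sheaf $\mathcal F=h^{-1}\mathcal M_m(F)$ is acyclic over $I$.

Apply 3.4 with $Z=Y_k$, for $k=r,r-1,\dots,0$ in turn. It shows that $\mathcal F$ is locally constant on $\{z\}\times I$ for every $z\in S_k$. Now take $z=0$. ∎

### Reference

[BMM] J. Briançon, Ph. Maisonobe, M. Merle, *Localisation de systèmes différentiels, stratifications de Whitney et condition de Thom*, Invent. Math. 117 (1994).

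## 4. Equimultiplicity along equisingular stratifications

A *stratification* of $(X,V)$ is a locally finite partition of $X$ into connected complex submanifolds with analytic closures and frontiers. We require that it satisfy the frontier condition and that $V$ be a union of strata.

**4.1. Definition.** A stratification is *topologically equisingular* if every point of every stratum $S\subset V$ has a neighbourhood $U$ with:

- a holomorphic submersion $t:U\to B$ onto a ball, which maps $S\cap U$ isomorphically onto $B$;
- a trivialization over $B$, each leaf of which lies in a stratum.

No regularity is required of the trivialization or of the limits of tangent spaces. Whitney stratifications qualify, by the Thom–Mather isotopy lemma. So does the stratification by $X\setminus V$, $V\setminus T$ and $T$ of a topologically trivial family of isolated singularities. The latter need not be a Whitney stratification [BS].

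**4.2. Theorem.** *For a topologically equisingular stratification of $(X,f^{-1}(0))$, every $\mathcal M_m(f)$ is locally constant on every stratum. In particular, the order of $f$ is constant on every stratum.*

*Proof.* The question is local, so we work in an open subset of $\mathbf C^n$. The sheaf $\mathcal M=\mathcal M_m(f)$ vanishes off $V$. For strata in $V$ we use descending induction on the dimension.

Let $x\in S$, and take $t$ and $h:Y\times B\to U$ as in 4.1. Then $S\cap U$ is a leaf $h(\{y_0\}\times B)$. After shrinking, the other strata which meet $U$ have larger dimension than $S$. By induction, $\mathcal M$ is locally constant on all the other leaves.

By 3.1 and 2.2, $SS(\mathcal M)$ contains no nonzero covector pulled back by $t$. By 3.3, $h^{-1}\mathcal M$ is acyclic over every segment $I\subset B$. By 3.4 with $Z=\{y_0\}$, the sheaf $\mathcal M|_{S\cap U}$ is locally constant along every segment.

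Apply 0.1 e) in each real coordinate direction of a small box in turn. It follows that $\mathcal M|_S$ is locally constant near $x$.

The last assertion follows from 1.2 ii). ∎

**4.3. Corollary.** *Let $F$ be topologically trivial. Suppose that $h_t$ carries a fixed stratification of $(Y,f_0^{-1}(0))$ to a topologically equisingular stratification of the fibre over $t$, for every $t$. Then the order of $f_t$ at $0$ is constant.*

*Proof.* Filter $Y$ by the dimension of the strata. By 4.2, the hypotheses of 3.6 hold for every $m$. Conclude by 1.2 ii). ∎

Statements 4.2 and 4.3 together prove Theorem A.

### Reference

[BS] J. Briançon, J.-P. Speder, *La trivialité topologique n'implique pas les conditions de Whitney*, C. R. Acad. Sci. Paris 280 (1975).

## 5. Singular loci of dimension at most two

In this section $f$ is reduced, so $\Sigma$ is the singular locus of $V$, and $\dim\Sigma\le2$. By a theorem of A'Campo [A] and Lê [L], homeomorphisms of pairs $(X,V)$ preserve $\Sigma$. We construct a filtration of $\Sigma$ from the topology alone, and show that it satisfies the hypotheses of 3.6.

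**5.1. Definition.** Let $Z\subset\Sigma$ be closed. A point $x\in Z$ is *$k$-regular in $Z$* if a neighbourhood of $x$ in $X$ is homeomorphic to $\mathbf R^{2k}\times cL$, where $cL$ is the open cone over a compact space $L$, in such a way that:

- $Z$ corresponds to $\mathbf R^{2k}\times\{\text{vertex}\}$;
- $V$ and $\Sigma$ correspond to products of $\mathbf R^{2k}$ with subcones.

Let $\Sigma_1$ be the set of points of $\Sigma$ which are not $2$-regular in $\Sigma$. Let $\Sigma_0$ be the set of points of $\Sigma_1$ which are not $1$-regular in $\Sigma_1$.

These sets are closed, and homeomorphisms of pairs preserve them.

Take a Whitney stratification compatible with $V$ and $\Sigma$. By Thom–Mather, the local topological type is constant along its strata, and is that of a product of the stratum with a cone. So $\Sigma_1$ is a union of strata of dimension at most $1$, and $\Sigma_0$ is a union of strata of dimension $0$. Both are therefore analytic.

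**5.2. Theorem.** *The sets $\Sigma\setminus\Sigma_1$ and $\Sigma_1\setminus\Sigma_0$ are smooth, and every $\mathcal M_m(f)$ is locally constant on each of them.*

We use two quoted results. The first is Mumford's theorem [Mu]: a normal surface germ with trivial local fundamental group is smooth. The second is the following.

**5.2.1. Lemma.** *Near any $x\in\Sigma$, the perverse sheaf $\phi_f$ has a simple constituent whose support passes through $x$ and is normal at $x$.*

*Proof.* We apply the theorem of Schnell and Yang [SY] on the center of minimal exponent. Near $x$, it provides a weight-graded piece of a generalized eigenspace of the monodromy on $\phi_f$, with the following property. This piece is a polarizable complex Hodge module, and the first nonzero step of its Hodge filtration is, up to a line bundle, the structure sheaf of a normal subvariety $Z\ni x$.

This Hodge module is a direct sum of modules with strict support. Since $\mathcal O_{Z,x}$ is indecomposable, it lies in a single summand, with strict support $Z'$. A nonzero coherent $\mathcal O$-submodule of that summand has support $Z'$. So $Z=Z'$ near $x$. ∎

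*Proof of Theorem 5.2.* Write $\mathcal M=\mathcal M_m(f)$. By the first part of the proof of 3.1, $\phi_f$ is locally constant on $\Sigma\setminus\Sigma_1$ and on $\Sigma_1\setminus\Sigma_0$.

*First case: $x\in\Sigma\setminus\Sigma_1$.* Near $x$, the surface $\Sigma$ is homeomorphic to $\mathbf R^4$. So $\mathbf C_\Sigma[2]$ is a simple perverse sheaf, and it is the only constituent of $\phi_f$.

By 5.2.1, $\Sigma$ is normal at $x$. By Mumford's theorem, it is smooth. Then $SS(\mathcal M)\subset SS(\phi_f)\subset T^*_\Sigma X$ by 2.2, and $\mathcal M|_\Sigma$ is locally constant by 0.1 a).

*Second case: $x\in\Sigma_1\setminus\Sigma_0$.* Work in a small product neighbourhood as in 5.1. There $S=\Sigma_1$ is an irreducible curve homeomorphic to $\mathbf R^2$, and $\Sigma=\mathbf R^2\times cK$ for a compact set $K$, possibly empty.

By the first case, $\Sigma\setminus S$ is a smooth surface. The connected components $K_i$ of $K$ thus give the two-dimensional irreducible components $Z_i=\mathbf R^2\times cK_i$ of $\Sigma$. They contain $S$ and are disjoint outside $S$.

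Each point of $S$ has a basis of neighbourhoods in which $Z_i\setminus S$ is connected. So $Z_i$ is locally irreducible, and its normalization $\nu_i:\widetilde Z_i\to Z_i$ is a homeomorphism. Put $\widetilde S_i=\nu_i^{-1}(S)$ and $\tilde x=\nu_i^{-1}(x)$.

(a) *$\widetilde Z_i$ and $\widetilde S_i$ are smooth.* At a general point of $\widetilde S_i$ both are smooth. There the local fundamental group of $\widetilde Z_i\setminus\widetilde S_i$ is $\mathbf Z$, generated by a meridian. By the product structure, this group maps isomorphically to the corresponding group at $\tilde x$.

The group at $\tilde x$ surjects onto the local fundamental group of $\widetilde Z_i\setminus\{\tilde x\}$, in which the meridian is trivial. By Mumford's theorem, $\widetilde Z_i$ is smooth at $\tilde x$.

Now $\widetilde S_i$ is a plane branch whose knot group is $\mathbf Z$. The commutator subgroup of the knot group of a branch is free, of rank the Milnor number [Mi]. So $\widetilde S_i$ is smooth.

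(b) *$S$ is smooth.* Consider the triangle
$$\bigoplus_i(\phi_f)_{Z_i\setminus S}\longrightarrow\phi_f\longrightarrow(\phi_f)_S.$$
The last term has constant cohomology sheaves on $S$, so its perverse constituents are all $\mathbf C_S[1]$.

The $i$-th summand of the first term comes, through the finite homeomorphism $\nu_i$, from a sheaf which is constructible for the smooth pair $(\widetilde Z_i,\widetilde S_i)$. Its perverse constituents have support $Z_i$ or $S$.

By 5.2.1, either $S$ or some $Z_i$ is normal at $x$. In the first event $S$ is smooth. In the second, $\nu_i$ is an isomorphism, and $S$ is smooth by (a).

It follows that each $\nu_i:\widetilde S_i\to S$ is a holomorphic bijection of smooth curves, hence an isomorphism.

(c) *$\mathcal M|_S$ is locally constant.* Let $\mathcal F$ be any sheaf which is locally constant on $\Sigma\setminus S$. Then $\mathcal F_{Z_i\setminus S}$ is the direct image under $\nu_i$ of a sheaf whose microsupport lies in the union of the zero section and the conormal bundle of $\widetilde S_i$.

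Let $\xi$ be a covector at a point of $S$, not conormal to $S$. By (b), $\nu_i^*\xi$ is not conormal to $\widetilde S_i$. So 0.1 c) gives
$$SS(\mathcal F_{\Sigma\setminus S})\big|_S\subset T^*_SX.\tag{6}$$

Apply (6) to $\phi_f$. Since $\phi_f|_S$ is locally constant, we get $SS(\phi_f)|_S\subset T_S^*X$. By 2.2, $SS(\mathcal M)|_S\subset T^*_SX$.

By the first case, (6) also applies to $\mathcal M$. The triangle $\mathcal M_{\Sigma\setminus S}\to\mathcal M\to\mathcal M_S$ then gives $SS(\mathcal M_S)\subset T^*_SX$. We conclude by 0.1 a). ∎

**5.3. Corollary (Theorem B).** *Let $F$ be topologically trivial, with $f_0$ reduced and $\dim\Sigma(f_0)\le2$. Then the multiplicity of $f_t$ at $0$ is constant.*

*Proof.* As in the proof of 3.6, we may assume $(*)$. After shrinking, the critical points of $f_t$ are then critical for $F$, and lie in $f_t^{-1}(0)$. By semicontinuity of fibre dimension, $\dim\Sigma(f_t)\le\dim\Sigma(f_0)\le\min(2,n-2)$. In particular $f_t$ is reduced.

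The homeomorphism $h_t$ carries the filtration $Y\supset\Sigma\supset\Sigma_1\supset\Sigma_0$ of $f_0$ to that of $f_t$. The sheaf $\mathcal M_m(f_t)$ is zero off $\Sigma(f_t)$. By 5.2, the hypotheses of 3.6 hold for every $m$. Conclude by 1.2 ii). ∎

For $n\le4$, every reduced germ has $\dim\Sigma\le2$.

## 6. Recapitulatory theorem

**6.1. Theorem.** *Let $F$ be a topologically trivial family of hypersurface germs in $\mathbf C^n$. Assume one of the following:*

1) *the trivialization respects topologically equisingular stratifications of the fibres, as in 4.3;*

2) *$f_0$ is reduced and its singular locus has dimension at most two;*

3) *$f_0$ is reduced and $n\le4$.*

*Then the following are independent of $t$ near $0$:*

A) *the stalks $\mathcal M_m(f_t)_0$, for all $m$;*

B) *the order of $f_t$ at $0$;*

C) *the Betti numbers of the Milnor fibre of the initial form of $f_t$;*

D) *the rank of the Hessian of $f_t$ at $0$, when this point is critical.*

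*The same invariants of a function $f$ are constant along the strata of any topologically equisingular stratification of $(X,f^{-1}(0))$.*

*Proof.* Assertion A) was obtained in the proofs of 4.3 and 5.3, and for stratifications in 4.2. Assertions B) and C) follow from 1.2. Assertion D) follows from them, since the Milnor fibre of a quadratic form of rank $r\ge1$ has the homotopy type of a sphere of dimension $r-1$. ∎

**6.2. Notice.** We have not proved that every topologically trivial family is equimultiple. By 3.6, what remains is a question about a single hypersurface: are the jet sheaves locally constant along its intrinsic topological strata?

Theorem 5.2 answers this when $\dim\Sigma\le2$. Its proof stops there because Mumford's theorem fails in dimension three, where a normal singular point can be a topological manifold point.

## Three complements

**Complement 1: earlier results on families.** Before [FP], equimultiplicity was known for quasihomogeneous and Newton non-degenerate families, among others; [E] is a survey.

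For non-isolated singularities, the known results concerned special classes. These include line singularities of special form [ER], families with constant Lê numbers, and Massey's aligned singularities [FP]. The last two are reduced to the isolated case by adding high powers of coordinates. That reduction requires control of polar invariants which topological triviality does not provide: the critical set can change its analytic type in such a family [F].

For isolated singularities, 6.1 C) goes back to [FP, Remark 8.2], and 6.1 D) to Sampaio [S].

**Complement 2: where the method comes from.** McLean [Mc] characterized the multiplicity of an isolated singularity by the Floer cohomology of the iterates of its monodromy. Budur, Fernández de Bobadilla, Lê and Nguyen [BFLN] conjectured that these groups are the cohomology of contact loci, whose Euler characteristics had been computed by Denef and Loeser [DL]. The sheaves $\mathcal M_m$ are a variant of contact loci. The suggestion to study the variation of contact loci in families is made in [FP].

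Replacing loops by trigonometric polynomials is the method of Conley and Zehnder [CZ]. The domain $Z_N$, open in the expanding directions and closed in the contracting ones, has the shape of a Conley index pair. Lemma 2.1.3 is a quantitative form of the contraction argument behind Braden's hyperbolic localization [B]. What is added here is Lemma 2.1.2, where the gradient inequality takes the place of a compactness theorem, and the use of microsupports to treat all strata at once.

**Complement 3: the case $m=1$.** By 1.3 and 2.2,
$$SS(\mathbf C_\Sigma)\subset SS(\phi_f).$$
This is a sheaf-theoretic counterpart of A'Campo's theorem on Lefschetz numbers [A].

For example, let $f$ be a form of degree at least two whose Hessian determinant vanishes identically. Its gradient map is not dominant, so by 0.2 a) a general linear form $\ell$ does not belong to $SS(\phi_f)$ at $0$. Hence the affine section $\Sigma\cap\{\ell=1\}$ has the cohomology of a point.

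## Bibliography of the complements

[B] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).

[BFLN] N. Budur, J. Fernández de Bobadilla, Q. T. Lê, H. D. Nguyen, *Cohomology of contact loci*, J. Differential Geom. 120 (2022).

[CZ] C. Conley, E. Zehnder, *The Birkhoff–Lewis fixed point theorem and a conjecture of V. I. Arnold*, Invent. Math. 73 (1983).

[DL] J. Denef, F. Loeser, *Lefschetz numbers of iterates of the monodromy and truncated arcs*, Topology 41 (2002).

[E] C. Eyral, *Zariski's multiplicity question – a survey*, New Zealand J. Math. 36 (2007).

[ER] C. Eyral, M. A. S. Ruas, *On the Zariski multiplicity conjecture for weighted homogeneous and Newton non-degenerate line singularities*, arXiv:1602.05732.

[F] J. Fernández de Bobadilla, *Topological equisingularity of function germs with 1-dimensional critical set*, arXiv:math/0603508.

[Mc] M. McLean, *Floer cohomology, multiplicity and the log canonical threshold*, Geom. Topol. 23 (2019).

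[S] J. E. Sampaio, *On the Arnold corank, the Zariski multiplicity, and the tangent Milnor fiber problems*, arXiv:2610.19357.
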